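# Universality of the theta point for two-dimensional polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Duplantier–Saleur theta point is stable. Add any sufficiently small finite-range self-interaction with threefold symmetry to their model of self-avoiding polygons on the hexagonal lattice. Then the fugacity and the attraction can be tuned so that the polygons converge to the SLE₆ loop measure in its natural parametrization. We also prove that the critical window in the attraction has width $N^{-3/7}$ for polygons with about $N$ steps. The main step shows that a percolation interface has exactly two relevant symmetric local perturbations, its length and its pivotal points.

## 1 Introduction

A self-avoiding chain whose monomers attract each other is expected to collapse at a critical attraction, called the theta point. De Gennes [dG] argued that this point is tricritical. Following [CJMS], Duplantier and Saleur [DS1] observed that for one particular interaction on the hexagonal lattice the chain has the law of a percolation interface. They predicted a size exponent $4/7$ and a crossover exponent $3/7$.

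The scaling limit for that particular interaction is now known. The interface converges to SLE₆ [Sm, CN1, CN2]. Garban, Pete and Schramm [GPS] constructed the limits of its length and pivotal measures. Holden, Li and Sun [HLS] identified them as Minkowski contents and proved convergence in the natural parametrization. The normalizations are pure powers [DGLZ]. See [OAI] for occupation measures of FK interfaces.

A generic change of the self-interaction destroys the correspondence with percolation. Whether the exponents survive was debated for many years [BN, DS2, VJS]. Nahum [Na] gave a field-theoretic argument that they do, and that there are exactly two relevant perturbations. This paper proves that prediction. There are two conclusions:

1. An open set of symmetric self-interactions has a theta point, and the scaling limit there is naturally parametrized SLE₆.
2. The crossover exponent at each of these points is $3/7$. To our knowledge this is new even for the original model.

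### 1.1 The scaling limit at the theta point

Identify the faces of the hexagonal lattice with their centres, which form the triangular lattice $\mathbb T$. Let $B(z,r)$ be the set of hexagons meeting the closed disc of radius $r$ about $z$, and let $B_r=B(0,r)$. For a set $\Lambda$ of hexagons, $E(\Lambda)$ is the set of their edges.

A *polygon* $\ell$ is an unrooted, unoriented simple cycle. It has $|\ell|$ edges, and $H(\ell)$ hexagons have an edge on it.

**Definition 1.1.** An *interaction* of range $r_0\ge10$ is a real function $U_0$ on the subsets of $E(B_{r_0})$ that vanishes on $\emptyset$ and is invariant under rotation by $2\pi/3$. We write $\|U\|=\max|U_0|$ and
$$U(\ell)=\sum_{z\in\mathbb T}U_0\big((\ell-z)\cap E(B_{r_0})\big).$$

Examples include nearest-neighbour contact energies and bending energies. Let $\mu^\eta_{U,p,q}$ be the measure that gives the rescaled polygon $\eta\ell$ the mass
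$$2^{-H(\ell)}\exp\big(p|\ell|+qH(\ell)+U(\ell)\big).\tag{1.1}$$
Thus $e^p$ is the fugacity, and lowering $q$ increases the attraction.

The Duplantier–Saleur point is $\mu^\eta_0:=\mu^\eta_{0,0,0}$. It is half the intensity measure of the interface loops of critical site percolation. Let $\nu$ be half the intensity measure of their scaling limit, the whole-plane CLE₆. We call $\nu$ the *SLE₆ loop measure* and parametrize its loops by $7/4$-dimensional Minkowski content.

The distance between parametrized loops of durations $T$ and $T'$ is
$$|T-T'|+\inf_{\pm,\,s_0}\ \sup_s|\ell(sT)-\ell'(s_0\pm sT')|.$$
Loops modulo parametrization carry the usual uniform distance. Measures on loops are said to *converge* if the integrals of $\Phi$ converge for every bounded continuous $\Phi$ that is supported on loops in a bounded set with diameter bounded below.

**Theorem 1.2.** *For every $r_0$ there is $\varepsilon_0>0$ such that the following holds. For each interaction $U$ of range $r_0$ with $\|U\|\le\varepsilon_0$ there are $p_U,q_U\in\mathbb R$ and $c_U>0$ such that, if each edge is traversed in time $c_U\eta^{7/4}$, then*
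$$\mu^\eta_{U,p_U,q_U}\longrightarrow\nu\qquad(\eta\to0)$$
*as measures on parametrized loops. Moreover $(p_U,q_U)\to(0,0)$ as $\|U\|\to0$.*

In particular a polygon of diameter $L$ typically has order $L^{7/4}$ steps, which is the size exponent $4/7$.

### 1.2 The crossover exponent

**Theorem 1.3.** *Let $U$ be as in Theorem 1.2. There is $\lambda_0>0$ with the following property. Suppose that $\eta^{-3/4}(q_\eta-q_U)\to\lambda$ with $|\lambda|\le\lambda_0$. Then one can choose $p_\eta\in\mathbb R$ so that $\mu^\eta_{U,p_\eta,q_\eta}\to\nu$ modulo parametrization if and only if $\lambda=0$.*

A macroscopic polygon has $N\asymp\eta^{-7/4}$ steps, so the window $\eta^{3/4}$ is of order $N^{-3/7}$.

Both theorems are perturbative. They do not cover the model with only nearest-neighbour attraction, and they do not describe the phases on either side of the theta point.

We close with an outline of the proof. In Section 3 we show that every symmetric local functional of the interface is a combination of a length term, a pivotal term, and an error that decays with exponent greater than 2. The couplings of [GPS] give a small unspecified gap above the exponent $1/4$, while we need a gap greater than $7/4$. We obtain it by combining radial SLE with a Lipschitz estimate for conformal deformations. Section 4 uses this result to control a renormalization map. Section 5 deduces the two theorems.

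## 2 Preliminaries

### 2.1 Notation and known results

Let $\mathbb D_r$ be the open disc of radius $r$ about 0. We use $\lesssim$ and $\asymp$ for bounds up to constants. The notation $f\lesssim R^{a+}$ means $f\le C_\kappa R^{a+\kappa}$ for every $\kappa>0$. Under $\mathbb P$, hexagons are independently black or white with probability $1/2$.

We use RSW estimates, including their form in terms of extremal length [KS], the BK inequality, and arm separation [Ke, No]. The probability $\alpha_n(r,R)$ of $n$ alternating arms satisfies [SW, DGLZ]
$$\alpha_2\asymp(r/R)^{1/4},\qquad\alpha_4\asymp(r/R)^{5/4},\qquad\alpha_6\lesssim(r/R)^{5/2}.\tag{2.1}$$
Two interfaces crossing a wedge force three arms in it. The half-plane three-arm exponent is 2, so by conformal invariance
$$\mathbb P[\text{two interfaces go from radius }r\text{ to }R\text{ in a given wedge of angle }7\pi/6]\lesssim(r/R)^{3/2}.\tag{2.2}$$

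Chordal interfaces converge to SLE₆, and the full collection of loops has a conformally invariant limit [Sm, CN1, CN2]. By [HLS, Theorem 1.4] and [DGLZ], there is $c_0>0$ such that in a smooth Jordan domain the chordal interface, with time $c_0\eta^{7/4}$ per edge, converges to naturally parametrized SLE₆. Minkowski content is additive along the curve [LR], so it gives no mass to multiple points.

**Lemma 2.1.** *With time $c_0\eta^{7/4}$ per edge, $\mu_0^\eta\to\nu$ as measures on parametrized loops.*

*Proof.* Couple the loops so that they converge almost surely. The number of macroscopic loops in a bounded set is uniformly integrable by BK. Cut a limiting loop into finitely many arcs, each inside a rational disc that does not contain the loop. By (2.2), the excursion in the disc that contains the arc has distinct endpoints. It is therefore part of the chordal interface between any two boundary points that separate these endpoints. Apply the chordal theorem to a countable dense set of such pairs. The parametrizations converge in probability, since the limiting one is a function of the curve. ∎

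### 2.2 Local operators

Let $\Lambda$ be a finite set of hexagons, and let $\partial\Lambda$ be the set of its outer neighbours. A colouring $\omega$ of $\Lambda\cup\partial\Lambda$ determines the interface edges in $E(\Lambda)$. Their components are loops and paths. We call the paths *strands* and their endpoints the *ends* of $\Lambda$. The ends depend only on the colouring $\xi$ of $\partial\Lambda$. The strands pair them in a *pattern* $\sigma(\omega)$.

An *operator* in $\Lambda$ is a real function $O(\omega,M)$, where $M$ is a set of components, such that $O(\omega,\emptyset)=0$. One should think of $M$ as the components that belong to the polymer. By restriction, $O$ is also an operator in every larger set.

For a pattern $\sigma$ and a nonempty $M\subset\sigma$, define
$$G_O(\Lambda,\xi;\sigma,M)=\mathbb E\big[O(\omega,M)\mathbf 1_{\sigma(\omega)=\sigma}\mid\xi\big].$$
We measure such arrays by
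$$|G|=\sum_\sigma\max_{\mathcal P}\sum_{M\in\mathcal P}|G(\sigma,M)|,$$
where $\mathcal P$ ranges over families of disjoint nonempty subsets of $\sigma$. Define the seminorms $\|O\|_\Lambda=\max_\xi|G_O(\Lambda,\xi)|$ and $\|O\|_r=\|O\|_{B_r}$.

**Lemma 2.2.** *Let $\Lambda_1,\dots,\Lambda_n\subset\Lambda$ be pairwise disjoint and nonadjacent, and let $O_i$ be an operator in $\Lambda_i$. Then $\|\prod O_i\|_\Lambda\le\prod\|O_i\|_{\Lambda_i}$.*

*Proof.* Condition on the colours outside $\bigcup\Lambda_i$. The patterns $\sigma_i$ of the $\Lambda_i$ then determine $\sigma$. They also determine the restriction $M_i\subset\sigma_i$ of each $M\subset\sigma$. The conditional array is the sum of $\prod_iG_{O_i}(\sigma_i,M_i)$ over the tuples $(\sigma_i)$ that produce $\sigma$. Disjoint sets $M$ have disjoint restrictions, so
$$\sum_{M\in\mathcal P}\prod_i|G_{O_i}(\sigma_i,M_i)|\le\prod_i\max_{\mathcal P_i}\sum_{M\in\mathcal P_i}|G_{O_i}(\sigma_i,M)|.$$
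Sum over $(\sigma_i)$ and take expectations. ∎

For $n=1$ the proof gives a *gluing rule*. The array in $\Lambda$ is an average of images of arrays in $\Lambda_1$ under linear maps that do not increase $|\cdot|$. Each map depends only on how the interfaces outside $\Lambda_1$ pair the ends. This also holds when $\Lambda_1$ is the unrevealed set of an exploration.

We use the following exploration, which produces the faces of [GPS]. Start from $B_R$ with a boundary colouring, or from another lattice domain containing $B_s$. While some hexagon of the current set touches an end and lies outside $B_s$, reveal it and remove it. Let $D_s$ be the final component containing $B_s$. It is simply connected.

Each revealed hexagon is joined to the initial boundary by its own colour. Hence $n$ ends of $D_s$ force $n$ alternating arms. For fixed $R/s>1$, the number of ends is tight. By (2.2) and a union bound, their mutual distances are at least $\delta s$ with probability $1-o_\delta(1)$ as $s\to\infty$. Both statements are uniform in $\xi$.

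### 2.3 Marked domains and states

A *marked domain* is a simply connected domain $D\ne\mathbb C$ containing 0, with an even number of distinct marked prime ends and alternately coloured boundary arcs. We use the Carathéodory topology: the Riemann maps converge locally uniformly, and the marked angles converge. Ends of $D_s$ that are far apart are also separated in harmonic measure. So the rescaled domains $D_s$ are tight, apart from those with no ends, which contribute zero.

A *core* is a compact set $\Gamma$ whose complement is a marked domain based at $\infty$, together with a pairing $\beta$ of its marked points and a nonempty subset $M_0\subset\beta$.

Let $\Gamma$ be a lattice core inside a lattice marked domain $D$. Percolation in $D\setminus\Gamma$, together with the links of $\beta$, pairs the marked points of $D$. Let $G_\Gamma(D;\sigma,M)$ be the probability that this pattern is $\sigma$ and that the strands in $M$ use exactly the links in $M_0$. Then $|G_\Gamma(D)|\le1$, and the gluing rule holds for these arrays too.

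**Lemma 2.3.** *Consider lattice objects whose mesh $\eta$ tends to 0.*

*(a) Let $D_\eta$ and $D'_\eta$ converge to the same marked domain $D$. Let $Z_\eta$ be a simply connected set of hexagons with arbitrary colours, lying in a fixed compact subset of $D$. Use the same percolation in $D_\eta\setminus Z_\eta$ and $D'_\eta\setminus Z_\eta$. With probability tending to 1, the ends are paired in the same way in both.*

*(b) If $D_\eta\to D$ and $\Gamma_\eta\to\Gamma\subset D$, then $G_{\Gamma_\eta}(D_\eta)$ has a limit $G_\Gamma(D)$. The limit is continuous, and $G_{u(\Gamma)}(u(D))=G_\Gamma(D)$ for conformal maps $u$ of $D$.*

*Proof.* (a) We use Kesten's fences [Ke]. Let $D^\delta$ be the image of $\mathbb D_{1-\delta}$ under the Riemann map of $D$, with radially projected marked points. It suffices to compare $D_\eta$ with the discretization of $D^\delta$, as $\eta\to0$ and then $\delta\to0$. Distances are measured in the conformal coordinate of $D_\eta$.

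Let $I$ be a black arc of $D^\delta$, and let $Q$ be its neighbourhood in $D^\delta$ of a small fixed width. Reveal successively the leftmost disjoint black crossings of $Q$ from its far side to $I$. Every black crossing meets one of them. Their number is tight, uniformly in $\delta$. With high probability none ends within $2\sqrt\delta$ of an endpoint of $I$.

When a crossing has just been revealed, the sites to its right and the sites outside $D^\delta$ are unexplored. Around its endpoint there are order $\log(1/\delta)$ disjoint half-annuli of large fixed modulus, with radii between $2\delta$ and $\sqrt\delta$. By RSW, each contains with probability at least $1/2$ a black path from the crossing to the corresponding arc of $D_\eta$. So with high probability all crossings extend. The same holds for white arcs.

On this event, every monochromatic connection between boundary arcs of $D^\delta\setminus Z_\eta$ persists in $D_\eta\setminus Z_\eta$, in the same homotopy class. In the universal cover, two ends are paired exactly when their black arcs are connected and their white arcs are connected. Hence the pairings agree.

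(b) Apply (a) at the outer boundary, and the same argument at the inner boundary. This reduces the claim to smooth boundaries, where convergence and conformal invariance follow from [CN1]. Continuity follows because the limit is the same along all approximating sequences. ∎

A *state in $\mathbb D_\rho$* is a finite signed measure $S$ on cores that lie in a compact subset of $\mathbb D_\rho$. Set
$$G_S=\int G_\Gamma\,dS(\Gamma),\qquad\|S\|_R=\sup_{D\supset\mathbb D_R}|G_S(D)|\quad(R\ge\rho).$$
Let $\|S\|_R^{(n)}$ be the same supremum over domains with at most $n$ marked points.

We write $S_\eta\to S$ for weak convergence of lattice states whose total variation measures are bounded and tight, with cores in a fixed compact subset of $\mathbb D_\rho$. Every state has such approximations. By Lemma 2.3 and tightness, $G_{S_\eta}$ can be replaced by $G_S$ on explored domains, with an error $o(1)$ in expectation. For $\rho\le r<R$, the gluing rule therefore gives
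$$\limsup_{\eta\to0}\|S_\eta\|_{\eta B_{R/\eta}}\le\|S\|_r,\qquad\|S\|_R\le\liminf_{\eta\to0}\|S_\eta\|_{\eta B_{r/\eta}}.\tag{2.3}$$

Now explore through dyadic radii and stop when at most $n$ ends remain. Using (2.1), we obtain
$$\|S\|_R\lesssim(\rho/R)^{a_n}\|S\|_\rho+\sum_{s=2^j\rho\le R}(s/R)^{a_n}\|S\|^{(n)}_s,\qquad(a_0,a_2,a_4)=(\tfrac14,\tfrac54,\tfrac52).\tag{2.4}$$
The sum vanishes when $n=0$.

## 3 The two relevant operators

An operator or state is *even* if it is invariant under exchanging the colours. It is *symmetric* if it is also invariant under rotation by $2\pi/3$. Every function of the unoriented polymer is even.

We define three symmetric operators in the single hexagon $\{0\}$.

- $\phi_2(M)$ is half the number of edges in $M$. Its translates sum to $|\ell|$.
- $H_0(M)=\mathbf 1_{M\neq\emptyset}$. Its translates sum to $H(\ell)$.
- $\phi_4(M)=(-1)^{|M|}$ if $M\ne\emptyset$ and the hexagon has exactly four ends. Otherwise $\phi_4(M)=0$.

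Suppose the hexagon has four ends, and only two of them are joined to the boundary of the domain. Flipping the hexagon then preserves the pattern and reverses the sign of $\phi_4$. So $G_{\phi_4}=0$ in domains with two marked points, and $\|\phi_4\|_r\lesssim r^{-5/4}$. With four marked points, $G_{\phi_4}(\sigma,M)$ is $(-1)^{|M|}/2$ times the probability that the hexagon has four ends, all joined to the marked points. Testing first with two marked points and then with four gives
$$\|a\phi_2+b\phi_4\|_r\asymp|a|r^{-1/4}+|b|r^{-5/4}.\tag{3.1}$$

**Theorem 3.1.** *There are linear functionals $a,b$ on symmetric operators such that, for $O$ in $B_r$ and $R\ge r$,*
$$\|O-a(O)\phi_2-b(O)\phi_4\|_R\lesssim(r/R)^{33/16}\|O\|_r.$$
*Moreover $b(H_0)\ne0$.*

We first prove an analogue for states and then return to the lattice.

### 3.1 Conformal deformations

Conformal maps in this section fix 0. Such a map $u$ acts on states by pushforward, written $u_*$.

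**Lemma 3.2.** *For each $m>0$ there is $\epsilon_0\in(0,1/4)$ with the following property. If $S$ is a state in $\mathbb D_1$, and $u$ is conformal on $\mathbb D_6$ with $|u-\mathrm{id}|\le\epsilon_0$, then $\|u_*S-S\|_4\le m\|S\|_1$.*

*Proof.* The functions $G_S$ with $\|S\|_1\le1$ are equicontinuous on the marked domains containing $\mathbb D_{5/2}$. To see this, take two sequences of domains with the same limit, and any sequence of such states. Discretize each term finely enough, and apply Lemma 2.3(a) with $Z_\eta$ the lattice ball of radius 2 together with its boundary. By the gluing rule and (2.3), the two arrays differ by at most $2+o(1)$ times the probability that the outside pairings differ, up to the discretization error. This tends to zero.

To bound $\|u_*S-S\|_4$, explore on the lattice from radius $7/2$ to radius 3. In the resulting domain $D$ we must bound the expectation of
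$$|G_{u_*S}(D)-G_S(D)|=|G_S(u^{-1}D)-G_S(D)|.$$
This is always at most $2\|S\|_1$. Outside an event of probability $m/4$, the domain $D$ lies in a fixed compact family. On that family $u^{-1}D\to D$ uniformly as $\epsilon_0\to0$. Equicontinuity completes the proof. ∎

Since deformations can be composed, this continuity improves to a Lipschitz bound. The argument adapts the averaging used to differentiate norm-continuous groups.

**Lemma 3.3.** *For every $N$ there are $C,\epsilon_0>0$ such that the following holds. Let $L\ge4$, and let $u$ be conformal on $\mathbb D_{2L}$ with $|u-\mathrm{id}|\le\epsilon\le\epsilon_0$. Then every state $S$ in $\mathbb D_1$ satisfies*
$$\|u_*S-S\|_L\le C(\epsilon+L^{-N})\|S\|_1.$$

*Proof.* Take $m=4^{-N}$ in Lemma 3.2. Put $T=u_*$, $n=\lfloor\epsilon_0/\epsilon\rfloor$ and $\bar T=n^{-1}\sum_{j<n}T^j$.

The iterates $u^j$ with $j\le n$ are within $\epsilon_0$ of the identity on $\mathbb D_{2L-1}$. By Lemma 3.2 and scaling, the maps $T^j-1$ and $1-\bar T$ have norm at most $m$ from $\|\cdot\|_\rho$ to $\|\cdot\|_{4\rho}$, for $1\le\rho\le L/4$. Choose the largest $k$ with $4^{k+1}\le L$, and use the identity
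$$T-1=(T-1)(1-\bar T)^k+\frac{T^n-1}{n}\sum_{i<k}(1-\bar T)^i.$$
The right side has norm at most $m^{k+1}+n^{-1}\sum_im^{i+1}$. ∎

Let $\mathcal U_R$ be the set of conformal maps of $\mathbb D_{R/12}$ with $u'(0)=1$. By Koebe's theorem, $|u(z)-z|\lesssim|z|^2/R$ on $\mathbb D_{R/24}$. For small $\kappa>0$ and large $R$, Lemma 3.3 gives
$$\|u_*S-S\|_{R^\kappa}\lesssim R^{-1+2\kappa}\|S\|_1\qquad(u\in\mathcal U_R).\tag{3.2}$$
Define
$$\mathcal E_S(R)=\sup_{u\in\mathcal U_R}\|u_*S-S\|_{R/3}.$$

### 3.2 The radial diffusion

Let $(\mathbb D_R,\theta)$ be the disc marked at angles $\theta_1<\dots<\theta_n<\theta_1+2\pi$, with the first arc black. Put
$$x_n=\frac{n^2-1}{12},\qquad h(\theta)=\prod_{i<j}\sin^{1/3}\frac{\theta_j-\theta_i}2.$$
The next proof uses the relation between multiple radial SLE and Dyson's Brownian motion [Ca, HL].

**Lemma 3.4.** *Let $S$ be a state in $\mathbb D_1$ with $\|S\|_1\le1$. Suppose that $n=2$ and $S$ is even, or that $n=4$ and $S$ is symmetric. Assume that for large $R$,*
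$$\mathcal E_S(R)+\|S\|_R^{(n-2)}\lesssim R^{-\chi},\qquad x_n<\chi<9/4.$$
*Then there is an array $d$ with $|d|\lesssim1$ such that, uniformly in $\theta$,*
$$G_S(\mathbb D_R,\theta)=d\,R^{-x_n}h(\theta)+O(R^{-\chi}).$$
*Also $\|S\|^{(n)}_R\lesssim|d|R^{-x_n}+R^{-\chi}$.*

*Proof.* Write $R=e^t$ and $g_t(\theta)=G_S(\mathbb D_R,\theta)$.

On the lattice, the array is a martingale as one interface is explored, until that interface approaches the core or another marked point. By Lemma 2.3, $G_S$ is a martingale for the limiting growth, which is radial SLE₆ by locality [LSW]. By conformal invariance this holds in every marked domain.

Grow the $n$ interfaces in turn by equal small capacity increments. Stop at a time $\tau$, when either the total capacity reaches $s\le1$ or two uniformized angles come within $\gamma$ of each other. The normalized map from the remaining domain onto $\mathbb D_{Re^{-\tau}}$ belongs to $\mathcal U_R$. Therefore
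$$|g_t(\theta)-\mathbb E\,g_{t-\tau}(\theta(\tau))|\le\mathcal E_S(R).$$
As the increments tend to zero, the angles converge to the diffusion with generator
$$\mathcal L=\frac1n\sum_i\big(3\partial_i^2+C_i\partial_i\big),\qquad C_i=\sum_{j\ne i}\cot\frac{\theta_i-\theta_j}2.$$

If two angles are within $\gamma$, then by RSW all $n$ interfaces reach radius $R/5$ with probability $o_\gamma(1)$. In that case $|g_{t-\tau}|\le\|S\|^{(n-2)}_{R/6}+o_\gamma(1)$. Let $Q_s$ be the semigroup of $\mathcal L$ killed at collisions. Sending $\gamma\to0$ gives
$$\|g_t-Q_sg_{t-s}\|_\infty\lesssim e^{-\chi t}\qquad(0\le s\le1).\tag{3.3}$$

We now analyse $Q$. The identity
$$\sum_iC_i^2=\sum_{i\ne j}\csc^2\frac{\theta_i-\theta_j}2-\frac{n(n^2-1)}3$$
gives $\mathcal Lh=-x_nh$. The $h$-transform has generator $n^{-1}\sum_i(3\partial_i^2+2C_i\partial_i)$. This is Dyson's circular motion. It has no collisions, it is reversible for $h^4d\theta$, and its heat kernel at time 1 is bounded [RR].

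The mean angle is an independent Brownian motion, whose $k$-th Fourier mode decays at rate $3k^2/n^2$. On vectors of sum zero, the Hessian of $-4\log h$ is at least $n/3$. By the Bakry–Émery criterion [BGL], the relative motion has spectral gap at least 1.

- For $n=4$, the function $g_t$ contains only modes $k\in3\mathbb Z$. On such functions the gap is at least $\min(1,27/16)=1$.
- For $n=2$, the eigenfunctions are $P_j(\cos\frac{\theta_2-\theta_1}2)\,e^{ik(\theta_1+\theta_2)/2}$, where $P_j$ is a Gegenbauer polynomial of degree $j$. Their rates are $j+\frac34(j^2+k^2)$. Evenness makes $g_t$ invariant under $(\theta_1,\theta_2)\mapsto(\theta_2,\theta_1+2\pi)$, so $j+k$ is even. The gap is then $5/2$.

In both cases, a function $f$ with the stated symmetry satisfies
$$Q_tf=e^{-x_nt}h\,\frac{\int fh^3}{\int h^4}+O\big(e^{-9t/4}\|f\|_\infty\big).$$
Iterate (3.3) and apply this estimate to each error term. Since $x_n<\chi<9/4$, the expansion of $g_t$ follows.

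Finally, let $D$ have conformal radius $R'\ge R$. Then $G_S(D)=G_{u_*S}(\mathbb D_{R'},\theta)$ for some $\theta$ and some $u\in\mathcal U_{R'}$. This gives the last assertion. ∎

### 3.3 Expansion of a symmetric state

**Proposition 3.5.** *Let $S$ be a symmetric state in $\mathbb D_1$ with $\|S\|_1\le1$. With two marked points,*
$$G_S(\mathbb D_R,\theta)=c(S)R^{-1/4}h(\theta)+O(R^{-9/4+}).$$
*If $c(S)=0$, then with four marked points,*
$$G_S(\mathbb D_R,\theta;\sigma,M)=(-1)^{|M|}d(S)R^{-5/4}h(\theta)+O(R^{-9/4+}).$$
*If also $d(S)=0$, then $\|S\|_R\lesssim R^{-9/4+}$. The functionals $c$ and $d$ are linear and bounded.*

*Proof.* **Step 1: even states.** By (3.2) and the case $n=0$ of (2.4), $\mathcal E_S(R)\lesssim R^{-5/4+}$. So Lemma 3.4 defines $c(S)$ for every even state, and $c$ is invariant under rotations. Apply (2.4) with $n=2$ and rescale. For an even state in $\mathbb D_\rho$ we get
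$$|c(S)|\lesssim\rho^{1/4}\|S\|_\rho,\qquad\|S\|_R\lesssim|c(S)|R^{-1/4}+(R/\rho)^{-5/4+}\|S\|_\rho.\tag{3.4}$$

**Step 2: threefold symmetry.** Let $S$ be symmetric and $u\in\mathcal U_R$. Let $u_1=u,u_2,u_3$ be the conjugates of $u$ by the three rotations, and let $T_i=(u_i)_*$. The three numbers $c(T_iS)$ are equal.

The quadratic Taylor coefficients of the $u_i$ sum to zero. Hence $|u_1\circ u_2\circ u_3(z)-z|\lesssim|z|^3/R^2$ on $\mathbb D_{2R^\kappa}$. By Lemma 3.3 and (3.4), $c((T_1T_2T_3-1)S)=O(R^{-2+})$. Now expand
$$T_1T_2T_3-1=\sum_i(T_i-1)+\sum_{i<j}(T_i-1)(T_j-1)+(T_1-1)(T_2-1)(T_3-1).$$
Apply (3.2) successively at the radii $R^\kappa,R^{2\kappa},R^{3\kappa}$. Each term with at least two factors contributes $O(R^{-2+})$ to $c$. It follows that $c(u_*S-S)=O(R^{-2+})$.

Applying (3.4) to the even state $u_*S-S$ now gives
$$\mathcal E_S(R)\lesssim R^{-2+}R^{-1/4}+R^{-1+}R^{-5/4+}\lesssim R^{-9/4+}.$$
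Lemma 3.4 yields the first expansion.

**Step 3: four marked points.** If $c(S)=0$, then $\|S\|^{(2)}_R\lesssim R^{-9/4+}$, so Lemma 3.4 applies with $n=4$. Shifting the labels by one while exchanging the colours preserves $G_S$. Hence $d(\sigma,M)=d_{|M|}$ for two numbers $d_1,d_2$. By (2.4), $\|S\|_R\lesssim R^{-5/4}$.

We claim that $d_1+d_2=0$. Take $\theta=(0,\pi/2,\pi,\pi+\gamma)$, and join the points 3 and 4 outside the disc. The value of $S$ on the resulting curve from 1 to 2 is
$$G_S(\{12,34\},\{12\})+G_S(\{14,23\},\{14,23\}).$$
Compare this with the disc in which the short arc is recoloured, leaving two marked points. On the lattice, suppose that at most two interfaces cross the half-annulus around the short arc between radii $\gamma R$ and $R/10$. Then the two configurations induce the same pairing outside the central ball of radius $R/2$. By (2.2), the two values differ by $O(\gamma^{3/2}\|S\|_{R/4})$.

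Multiply by $R^{5/4}$ and let $R\to\infty$. We get $|d_1+d_2|\gamma^{1/3}\lesssim\gamma^{3/2}$, which proves the claim. Set $d(S)=d_2$. If it vanishes, then (2.4) with $n=4$ gives the last bound. ∎

### 3.4 Proof of Theorem 3.1

We first turn an operator $O$ in $B_r$ into a lattice state. Fix $L$ so that a black arm from radius $r$ to radius $Lr$ has probability at most $1/4$. Run the exploration of Section 2.2 outwards, from $B_r\cup\partial B_r$ to radius $Lr$, and fill in the bounded unrevealed components. This gives a marked set $\Gamma$ that is independent of the colours in $B_r$. The interfaces inside $\Gamma$ give a pairing $\beta$.

Give the core $(\Gamma,\beta,M_0)$ the weight
$$\mathbb E\big[O(\omega,\text{the strands of }B_r\text{ used by }M_0)\,;\ \Gamma,\beta\big].$$
This state has the same arrays as $O$ in all domains containing $B_{2Lr}$. On the sets $\Gamma$ with $2k$ marked points, its total variation is at most $2^k\|O\|_r$ times the law of $\Gamma$. By BK, those sets have probability at most $4^{-k}$. After scaling by $1/(2Lr)$, the states with $\|O\|_r\le1$ are therefore bounded and tight. If $O$ is symmetric, we may take the state to be symmetric by averaging.

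Take symmetric operators $O_r$ with $\|O_r\|_r\le1$ and $r\to\infty$. Along a subsequence, the states of $O_r$, $r^{1/4}\phi_2$ and $r^{5/4}\phi_4$ converge to states $S,S_2,S_4$ in $\mathbb D_1$. By (2.1) and the discussion before (3.1),
$$c(S_2)\gtrsim1,\qquad c(S_4)=0,\qquad d(S_4)\gtrsim1.$$
So there are bounded $a',b'$ for which both $c$ and $d$ vanish on $S-a'S_2-b'S_4$. Proposition 3.5 and (2.3) give
$$\limsup_{r\to\infty}\ \inf_{a,b}\|O_r-a\phi_2-b\phi_4\|_{R_1r}\le CR_1^{-17/8}$$
for all large $R_1$, with $C$ universal. Fix $R_1$ large. For all large $r$ and all symmetric $O$ in $B_r$, we conclude that
$$\min_{a,b}\|O-a\phi_2-b\phi_4\|_{R_1r}\le R_1^{-33/16}\|O\|_r.$$

Iterate this at the radii $s_k=R_1^kr$. By (3.1), the coefficients subtracted at step $k$ satisfy
$$|a_k|s_k^{-1/4}+|b_k|s_k^{-5/4}\lesssim R_1^{-33k/16}\|O\|_r.$$
Their sums define $a(O)$ and $b(O)$, and summing the tails gives the stated estimate. Small $r$ and intermediate radii follow from monotonicity of the seminorms. By (3.1) the coefficients are unique, and hence linear in $O$.

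Finally, consider a disc of radius $R$ with four equally spaced marked points, and the quantity $\sum_{\sigma,M}(-1)^{|M|}G(\sigma,M)$. It vanishes for $\phi_2$, which is additive in $M$. For $H_0$ it is minus the probability that both strands touch the hexagon 0. This has order $R^{-5/4}$, so $b(H_0)\neq0$. ∎

## 4 Renormalization of the self-interaction

We use a polymer representation in the spirit of Brydges and Yau [BY]. To avoid confusion with $\ell$, its pieces are called clusters. We choose a large scale ratio $R\ge24$, then a large constant $A$, then a small $\varepsilon$, and finally $\varepsilon_0$. All of them depend only on $r_0$. Let $r_k=R^kr_0$.

### 4.1 One step

A *cluster* at scale $r$ is a finite nonempty set $X\subset\mathbb T$ that is connected by steps of length at most $3r$. Two clusters are *compatible* if their distance exceeds $3r$.

An *activity* $K$ assigns to each cluster $X$ an operator $K(X)$ in $X^r=\bigcup_{z\in X}B(z,r)$. It is *symmetric* if it is even and covariant under translations and rotation by $2\pi/3$. Its seminorm is
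$$\|K\|=\sup_z\sum_{X:\,\operatorname{dist}(z,X)\le r}A^{|X|}\,\|K(X)\|_{X^r}.$$

Let $f_z$ be the translate to $z$ of $\exp(p\phi_2+qH_0+U_0)-1$, and put $K_0(X)=\prod_{z\in X}f_z$. Expanding $\prod_z(1+f_z)$ gives the case $k=0$ of
$$e^{p|\ell|+qH(\ell)+U(\ell)}=\sum_{\{X_i\}\text{ compatible at scale }r_k}\ \prod_iK_k(X_i)(\ell).\tag{4.1}$$

We pass from scale $r$ to $r'=Rr$ as follows. For each cluster $X$, independently choose a uniformly random maximal $(r'/2)$-separated subset $\hat X$. Then $\hat X$ is a cluster at scale $r'$, and $X^r\subset\hat X^{r'}$. If $|\hat X|\ge2$, each of the disjoint discs of radius $r'/4$ about its points contains at least $R/12$ points of $X$. Hence
$$|\hat X|\le\max(1,|X|/2).\tag{4.2}$$
For a cluster $Y$ at scale $r'$, define
$$K'(Y)=\sum_{n\ge1}\ \sum_{\{X_1,\dots,X_n\}\text{ compatible}}\operatorname{Prob}\Big[\bigcup_i\hat X_i=Y\Big]\prod_iK(X_i).$$

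Old clusters that contribute to compatible new clusters are automatically compatible. So (4.1) is preserved when $K_{k+1}=K_k'$, and so is symmetry. The sum in (4.1) stays finite, because $K_k(X)(\ell)=0$ unless every point of $X$ is within $r_0+2$ of $\ell$.

Write $K'=\mathbf PK+\mathbf LK+\mathbf Q(K)$. Here $\mathbf P$ collects the terms with $n=1$ and $|X_1|=1$. The map $\mathbf L$ collects the other terms with $n=1$, and $\mathbf Q$ collects those with $n\ge2$.

**Lemma 4.1.** *With universal constants, $\|\mathbf LK\|\le CR^2A^{-1}\|K\|$. If $\|K\|,\|\tilde K\|\le cR^{-2}$, then*
$$\|\mathbf Q(K)-\mathbf Q(\tilde K)\|\le CR^4(\|K\|+\|\tilde K\|)\|K-\tilde K\|.$$
*These bounds need no symmetry. They hold for any family of operator seminorms that satisfies Lemma 2.2.*

*Proof.* A disc of radius $r'$ is covered by $O(R^2)$ discs of radius $r$. If $|X|\ge2$, then $|\hat X|\le|X|-1$. This proves the first bound.

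By (4.2), $(eA)^{|\hat X|}\le eA^{|X|}$. Therefore
$$t:=\sup_z\sum_X\mathbb E\big[(eA)^{|\hat X|};\ \operatorname{dist}(z,\hat X)\le3r'\big]\,\|K(X)\|_{X^r}\le CR^2\|K\|.$$
In a term of degree $n$, the sets $\hat X_i$ form a connected graph under incompatibility. Apply Lemma 2.2, and bound the sum by a sum over spanning trees rooted at a cluster near $z$. Sum from the leaves. A vertex with $j$ children costs a factor $|\hat X|^j/j!\le e^{|\hat X|}$, and there are at most $4^n$ rooted plane trees. So the term of degree $n$ has seminorm at most $(Ct)^n$. The same bound holds for the associated multilinear form, which proves the second claim. ∎

### 4.2 Tuning the two parameters

For a symmetric activity $K$ at scale $r$, let $a,b$ be the functionals of Theorem 3.1 evaluated at $K(\{0\})$. Regard $\phi_2$ and $\phi_4$ as activities carried by singletons, and set
$$w=A\,(r^{7/4}a,\ r^{3/4}b),\qquad J=K-a\phi_2-b\phi_4.$$
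We use the maximum norm on $\mathbb R^2$. By (3.1) and Theorem 3.1,
$$\|K\|\asymp|w|+\|J\|,\qquad\|\mathbf PJ\|\le CR^{-1/16}\|J\|.$$
Also $\mathbf LK=\mathbf LJ$.

Let $\mathbf D=\operatorname{diag}(R^{7/4},R^{3/4})$, and let $\Delta$ denote differences between two small symmetric activities $K,\tilde K$. Lemma 4.1 gives
$$|\Delta w'-\mathbf D\Delta w|+\|\Delta J'\|\le\kappa\|\Delta J\|+C_R(\|K\|+\|\tilde K\|)(|\Delta w|+\|\Delta J\|),\tag{4.3}$$
where $\kappa=C(R^{-1/16}+R^2/A)$.

Since $\|K_0(X)\|\le C(r_0)\|f_0\|_\infty^{|X|}$, the activity $K_0$ is analytic in $(U,p,q)$ near zero. Its linear part in $(p,q)$ is $p\phi_2+qH_0$. Because $b(H_0)\ne0$, we can use $w_0$ as a local coordinate in place of $(p,q)$. For small $\varepsilon$ and then small $U$, on the square $|w_0|\le\varepsilon$ we have
$$\|J_0\|\le2C_0\varepsilon,\qquad\|\Delta J_0\|\le C_0|\Delta w_0|,$$
where $C_0\ge1$ depends only on $r_0$. Choose $R$ and $A$ so that $\kappa C_0$ is small.

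From now on implicit constants may depend on $R$ and $A$. Let $\mathcal W_n$ be the set of parameters in this square for which $|w_k|\le\varepsilon$ for all $k\le n$.

**Proposition 4.2.** *The sets $\mathcal W_n$ have exactly one common point $(p_U,q_U)$, and it tends to 0 with $U$. Let $\Delta$ denote differences from the trajectory of this point. There are $c,\zeta_U>0$ such that the following hold.*

*(i) On $\mathcal W_n$, we have $\|K_k\|\lesssim\varepsilon4^{-k}+4^{k-n}|\Delta w_n|$ for $k\le n$. A path of parameters that starts in $\mathcal W_n$ stays there as long as $|\Delta w_n|\le\varepsilon/2$.*

*(ii) On $\mathcal W_n$, we have $|\Delta w_n|\gtrsim r_n^{3/4}|\Delta q|$. Conversely, if $|\Delta q|\le cr_n^{-3/4}$, there is $p$ with $(p,q)\in\mathcal W_n$ and $|\Delta w_n|\lesssim r_n^{3/4}|\Delta q|$.*

*(iii) Let $|m|\le c$. Let $K$ have parameters $(U,\ p_U+mr_n^{-7/4}/\zeta_U,\ q_U)$, and let $\tilde K$ have parameters $(0,\ mr_n^{-7/4},\ 0)$. Then for $k\le n$,*
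$$\|\Delta K_k\|+\|\tilde K_k\|\lesssim|m|(r_k/r_n)^{7/4}.$$
*For each fixed $i$, $\|K_{n-i}-\tilde K_{n-i}\|\to0$ as $n\to\infty$, uniformly in $m$.*

*Proof.* Apply (4.3) with $\tilde K=0$. By induction, on $\mathcal W_n$ and for $k\le n$,
$$\|J_k\|\le2C_0\varepsilon,\qquad|w_{k+1}-\mathbf Dw_k|\le\varepsilon/2.\tag{4.4}$$
For two points of $\mathcal W_n$, another induction gives
$$|\Delta w_{k+1}-\mathbf D\Delta w_k|+\|\Delta J_{k+1}\|\le e_k|\Delta w_k|,\tag{4.5}$$
where $e_{-1}=C_0$ and $e_k=\kappa e_{k-1}+C(\|K_k\|+\|\tilde K_k\|)\le1/4$. In particular $|\Delta w_{k+1}|\ge4|\Delta w_k|$.

We claim that $w_n$ is a homeomorphism from $\mathcal W_n$ onto the square. Suppose this holds for $n$, and fix $v$ in the square. By (4.4) and (4.5), the map
$$w_n\mapsto\mathbf D^{-1}\big(v-(w_{n+1}-\mathbf Dw_n)\big)$$
is a contraction of the square. Its fixed point is the unique solution of $w_{n+1}=v$, which proves the claim.

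The sets $\mathcal W_n$ are thus nonempty, compact and nested, and their diameters tend to zero. This gives $(p_U,q_U)$. The construction also works with any smaller $\varepsilon$ once $U$ is small enough, so $(p_U,q_U)\to0$.

(i) On the distinguished trajectory, $|w_k|\le\|J_k\|$ for all $k$. Otherwise comparison with the zero activity would make $|w_k|$ grow geometrically from some step onwards. So (4.3) gives $\|J_{k+1}\|\le\|J_k\|/4$. Together with (4.5), this proves the first assertion.

By (4.4), $|w_k|\le\varepsilon/4$ on $\mathcal W_n$ for $k<n$. The same bound holds for all $k$ on the distinguished trajectory. This proves the second assertion.

It also follows that, for differences from the distinguished trajectory, $\sum_{k<n}e_k\le2\kappa C_0+O(\varepsilon)$. This sum is small.

(ii) The vectors $y_k=R^{3(n-k)/4}\Delta w_k$ satisfy
$$|y_k-\operatorname{diag}(R^{-1},1)\,y_{k+1}|\le e_k|y_k|.$$
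Hence $|y_0|\le2|\Delta w_n|$, which is the first assertion.

Now choose the parameter with $\Delta w_n=(0,t)$, where $|t|\le\varepsilon/2$. Then $|y_0-(0,t)|\le|t|/4$. The second coordinate of $\Delta w_0$ is $Ar_0^{3/4}b(H_0)\Delta q+O(\varepsilon|\Delta w_0|)$. So $b(H_0)\Delta q$ has the sign of $t$ and is of order $|t|r_n^{-3/4}$. The intermediate value theorem gives the converse.

(iii) Take $\Delta q=0$, and put $m_k=|\Delta p|r_k^{7/4}$ and $y_k=r_k^{-7/4}\Delta w_k/\Delta p$. Then $y_0=(A,0)+O(\varepsilon)$, and
$$|y_{k+1}-\operatorname{diag}(1,R^{-1})\,y_k|\le e_k|y_k|.$$
So $y_k$ is bounded and its first coordinate stays close to $A$. Thus $\|\Delta K_k\|\lesssim m_k$, the parameter lies in $\mathcal W_n$, and $e_k\lesssim2^{-k}+m_k$.

For $j\le k$, the first coordinates of $y_j$ and $y_k$ differ by $O(2^{-j}+m_k)$. The second coordinate of $y_k$ and the ratio $\|\Delta J_k\|/m_k$ are both $O(2^{-k}+m_k)$. For fixed $j$, $y_j$ has a limit as $\Delta p\to0$, by analyticity. As $j\to\infty$ these limits converge to a vector $(A\zeta_U,0)$ with $\zeta_U>0$. Therefore
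$$\|\Delta K_k-\zeta_U\,\Delta p\,\phi_2\|\lesssim m_k^2+o(1)\qquad(k\to\infty).$$

When $U=0$, the distinguished trajectory is zero and $\zeta_0=1$. It follows that $\|K_{n-j}-\tilde K_{n-j}\|\lesssim R^{-7j/2}+o(1)$ for each fixed $j$. By (4.3), each further step multiplies this difference by at most $R^2$. Let $n\to\infty$ and then $j\to\infty$. ∎

## 5 Convergence of the polymer and the critical window

### 5.1 Macroscopic observables

Fix disjoint closed sets $V_0,\dots,V_N$, called *obstacles*. Each is the closure of a domain bounded by finitely many smooth closed curves, and $V_0$ contains a neighbourhood of infinity.

The *itinerary* of a path of mesh $\eta$ is the list of obstacles visited by its vertices, with consecutive repetitions deleted. For a loop it is taken up to rotation and reversal. A *test function* is a bounded function $F$ of the itinerary that vanishes unless the loop avoids $V_0$ and visits at least two obstacles.

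We refine the seminorms of Section 2.2. Let the pattern also record the itinerary of each strand. Let it also list, in uniformly random order, the itineraries of the loops that visit at least two obstacles, and allow $M$ to contain these loops. Denote the resulting seminorms of operators and activities by $\|\cdot\|_*$.

Itineraries can be concatenated, so Lemma 2.2 holds with the same proof. Hence so does Lemma 4.1. We have $\|\cdot\|\le\|\cdot\|_*$, with equality for operators on sets that stay away from the obstacle boundaries.

Let $n=n(\eta)$ be the largest integer with $\eta r_n\le c'$. Here $c'\le1$ depends on the obstacles. It is chosen so that at scales below $10c'$ one sees at most one obstacle, with a nearly straight boundary.

**Lemma 5.1.** *At each scale $r_k$ with $k<n$, and with a universal constant $C$,*
$$\|\mathbf PK\|_*\le CR^2\|K\|+CR^{-1/2}\|K\|_*.$$

*Proof.* Let $r=r_k$. Singletons farther than $2r$ from the obstacle boundaries contribute only to the first term. Let $z$ be within $2r$ of the boundary of an obstacle $V$, in lattice units. Reveal $B(z,Rr)\setminus B(z,r)$.

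By (2.2), except with probability $O(R^{-3/2})$, at most one interface crosses this annulus while avoiding $V$. On that event, every strand of the large ball that enters the small ball visits $V$. The refined pattern of the large ball then depends on the small ball only through its ordinary pattern. So an operator $O$ in $B(z,r)$ satisfies
$$\|O\|_{*,B(z,Rr)}\le\|O\|_{B(z,r)}+CR^{-3/2}\|O\|_{*,B(z,r)}.$$
Within a disc of radius $Rr$, these points $z$ are covered by $O(R)$ discs of radius $r$. ∎

We may assume that $R$ and $A$ were chosen to make $CR^{-1/2}$ and $CR^2/A$ at most $1/4$. Iterating Lemma 5.1 shows that $\|a\phi_2+b\phi_4\|_*\lesssim|w|$ at every scale up to $r_n$. Combining this with Lemma 4.1 and (4.3) gives
$$\|J_{k+1}\|_*\le\tfrac12\|J_k\|_*+C\|J_k\|+C\|K_k\|_*^2,\qquad\|K_k\|_*\le\|J_k\|_*+C|w_k|.$$
These constants do not depend on the obstacles. So one choice of $\varepsilon$ ensures $\|K_k\|_*\lesssim\varepsilon$ on $\mathcal W_n$ for every family of obstacles.

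By (4.3), $\|J_{k+1}\|\le\kappa\|J_k\|+C\|K_k\|^2$. Proposition 4.2(i) now gives, uniformly on $\mathcal W_n$,
$$\|K_n\|_*\lesssim|\Delta w_n|+o(1),\qquad\|J_n\|_*\lesssim|\Delta w_n|^2+o(1).\tag{5.1}$$

By (4.1),
$$\mu^\eta_{U,p,q}(F)=\frac12\sum_{\{X_i\}}\mathbb E\sum_\ell F(\eta\ell)\prod_iK_n(X_i)(\ell),\tag{5.2}$$
where $\ell$ ranges over the percolation loops. Apply Lemma 2.2 in a ball large enough to contain all the loops and operators involved. It bounds each term by $\|F\|_\infty\prod_i\|K_n(X_i)\|_*$.

The contributing clusters lie in a bounded number of discs of radius $r_n$. So (5.2) is dominated term by term by the series for $\|F\|_\infty\exp(C\|K_n\|_*)$, where $C$ depends on the obstacles. In particular it is Lipschitz in $K_n$.

Define
$$\mathcal A_F=\eta^{7/4}\mu_0^\eta(F\,|\ell|),\qquad\mathcal B_F=\tfrac12\eta^{3/4}\,\mathbb E\sum_\ell F(\eta\ell)\sum_z\phi_{4,z}(\ell).$$
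Both are bounded, by the estimates above. Let $a_n,b_n$ be the coefficients of $\phi_2,\phi_4$ in $K_n$. Then (5.1) and (5.2) give, uniformly for $|F|\le1$,
$$\mu^\eta_{U,p,q}(F)-\mu_0^\eta(F)=\eta^{-7/4}a_n\mathcal A_F+\eta^{-3/4}b_n\mathcal B_F+O(|\Delta w_n|^2)+o(1).\tag{5.3}$$

Write $\mu^\eta_U=\mu^\eta_{U,p_U,q_U}$. By (5.3), the itinerary measures under $\mu_U^\eta$ and $\mu_0^\eta$ are asymptotically equal in total variation.

### 5.2 Proof of Theorem 1.2

Let $V_{N+1}$ be the complement of the obstacles, and put
$$\tau_i=\eta^{7/4}\sum_{z:\,\eta z\in V_i}\phi_{2,z}(\ell),\qquad0\le i\le N+1.$$

**Lemma 5.2.** *For every test function $F$ and all sufficiently small $m\in\mathbb R^{N+2}$, the integrals $\mu_U^\eta(Fe^{m\cdot\tau/\zeta_U})$ and $\mu_0^\eta(Fe^{m\cdot\tau})$ are bounded, and their difference tends to zero.*

*Proof.* These are models whose fugacity is constant on each $V_i$. Let $K$ and $\tilde K$ be their trajectories. A singleton activity at scale $r$ involves only the $f_z$ in its own ball. So farther than $2r$ from the boundaries, it agrees with one of the symmetric trajectories $K^{(i)},\tilde K^{(i)}$ of Proposition 4.2(iii).

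Within a disc of radius $Rr$, the remaining singletons are covered by $O(R)$ discs of radius $r$. As long as the seminorms are small, Lemma 4.1 therefore gives, for our large $R$,
$$\|K_{k+1}-\tilde K_{k+1}\|_*\le R^{3/2}\|K_k-\tilde K_k\|_*+C\max_i\|K_k^{(i)}-\tilde K_k^{(i)}\|.\tag{5.4}$$

The same inequality compares each model with its own version at $m=0$. Since $3/2<7/4$, those differences are $O(|m|(r_k/r_n)^{7/4})$. So the seminorms do stay small, and for each fixed $j$,
$$\|K_{n-j}-\tilde K_{n-j}\|_*\lesssim R^{-7j/4}+o(1).$$
Apply (5.4) over the last $j$ steps, using Proposition 4.2(iii). This gives $\limsup\|K_n-\tilde K_n\|_*\lesssim R^{-j/4}$. Let $j\to\infty$ and use (5.2). ∎

Itineraries are tight under $\mu^\eta_0$, and hence under $\mu_U^\eta$. Laplace transforms near zero determine a measure. Thus (itinerary, $\tau/\zeta_U$) under $\mu_U^\eta$ and (itinerary, $\tau$) under $\mu_0^\eta$ have the same subsequential limits. Set $c_U=c_0/\zeta_U$.

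*Tightness.* Fix $T$ and $\delta$. Take as obstacles $V_0=\{|z|\ge2T\}$ and thin vertical bars across $\mathbb D_T$ at spacing $\delta/10$. Take a second family with horizontal bars. An arc in $\mathbb D_T$ of diameter at least $\delta$ visits two bars of one family.

By (5.3), the loops in $\mathbb D_T$ of diameter at least $\delta$ have bounded $\mu_U^\eta$-mass. The maximal number $\mathcal N_\delta$ of disjoint arcs of diameter at least $\delta$ is also tight. This holds for every $\delta$, so the loops are tight modulo parametrization [AB].

*Identification.* Take as obstacles rounded squares that fill a fraction $1-\gamma$ of each cell of a grid of mesh $\gamma$ in $[-2T,2T]^2$. Let $V_0$ be the smoothed exterior. Translate the whole family by a uniform vector in $[0,\gamma]^2$. A fixed point then misses all obstacles with probability $O(\gamma)$.

Given a loop that avoids $V_0$, let $\ell^\gamma$ join the centres of the squares in its itinerary. If $\mathcal N_\delta\le k$, the loop can be cut at $k+1$ or fewer vertices into arcs of diameter at most $2\delta$. With probability $1-O(k\gamma)$ over the translation, all these vertices lie in squares. In that case $\ell^\gamma$ is within $O(\delta+\gamma)$ of the loop.

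Approximate the occupation measure by moving the mass in each square to its centre and discarding the rest. Under $\mu_0^\eta$, the discarded mass of a macroscopic loop has average $O(\gamma)$. By Lemma 5.2 it is also small in measure under $\mu_U^\eta$.

Both approximations are functions of the itinerary and the $\tau_i$. Test against a bounded Lipschitz function of the loop and its occupation measure. Then let $\eta\to0$, $\gamma\to0$, $k\to\infty$ and $\delta\to0$, in that order. By Lemmas 2.1 and 5.2, the pair converges to the SLE₆ loop together with its Minkowski measure.

*Parametrization.* Localize to finite measures and use Skorokhod's representation. Parametrize the limiting loop naturally, and parametrize the polygons on the same circle so that they converge uniformly. Their discrete times define measures on this circle.

Any weak limit of these measures pushes forward to the Minkowski measure of the loop. That measure gives no mass to multiple points, so the limit is Lebesgue measure. The time changes therefore converge uniformly to the identity. ∎

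### 5.3 Proof of Theorem 1.3

**Lemma 5.3.** *There are nonnegative, $\nu$-almost everywhere continuous test functions $F_1,F_2$ such that the determinant of the matrix with rows $(\mathcal A_{F_i},\mathcal B_{F_i})$ stays bounded away from zero as $\eta\to0$.*

*Proof.* Let $V_1=\overline{\mathbb D}_1$, $V_2=\{2\le|z|\le3\}$ and $V_0=\{|z|\ge T\}$. Let $F_1$ be the indicator that the loop visits $V_1$ and $V_2$ and avoids $V_0$. It is almost everywhere continuous by (2.2). For fixed $T$, $\mathcal A_{F_1}\asymp1$.

When the hexagon $z$ has four ends, one of its colours produces a single loop $\ell$. The other produces two loops $\ell',\ell''$. Therefore
$$\mathcal B_{F_1}=\tfrac14\eta^{3/4}\sum_z\mathbb E\big[F_1(\ell)-F_1(\ell')-F_1(\ell'')\,;\ z\text{ has four ends}\big].$$

Consider first the terms with $\eta z\in\mathbb D_4$. Let $s$ be the dyadic size of the smaller of $\ell'$ and $\ell''$, truncated at a small multiple of $1/\eta$. There are four arms from $z$ to distance $s$. If $s$ is below the truncation, the term vanishes unless the small loop changes the itinerary. For that, $z$ must lie within $O(s)$ of an obstacle boundary, and both branches of the larger loop must avoid this obstacle from distance $O(s)$ to a macroscopic distance. By (2.1) and (2.2), the sum of these terms is bounded in absolute value, uniformly in $T$, by
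$$C\sum_{s\le1/\eta\text{ dyadic}}\frac s\eta\,s^{-5/4}(s\eta)^{3/2}\lesssim\eta^{-3/4}.$$

Sites within a bounded lattice distance of $\partial V_0$ make a negligible positive contribution, by (2.2). All other terms are nonpositive. Indeed, if $F_1(\ell)=1$, then one of $\ell',\ell''$ runs from $z$ to $V_1$, and so it crosses $V_2$.

Now let $T/3\le|\eta z|\le T/2$. The term equals $-1$ when $F_1(\ell')=1$ and $\ell''$ visits $V_0$. By arm separation and RSW, this has probability at least $c(\eta/T)^{5/4}T^{-1/4}$. Summing, we get
$$\limsup_{\eta\to0}\mathcal B_{F_1}\le C-cT^{1/2}.$$
Fix $T$ so that this is negative.

Finally put $F_2(\ell)=F_1(\ell/L)$. Then $\mathcal A_{F_2}\asymp L^{7/4}$ and $|\mathcal B_{F_2}|\lesssim L^{3/4}$. A large $L$ proves the lemma. ∎

Suppose first that $\lambda=0$. Take the largest $n$ with $r_n\le1/\eta$, and choose $p_\eta$ by Proposition 4.2(ii). Then $\max_{k\le n}|\Delta w_k|\to0$. So (5.3) tends to zero for every family of obstacles. The tightness and identification arguments of Section 5.2, without the occupation measure, give convergence to $\nu$.

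Now suppose that $\lambda\ne0$. Use a scale $n$ that is suitable for both $F_1$ and $F_2$, and put
$$\Psi(p)=\max_{i=1,2}\big|\mu^\eta_{U,p,q_\eta}(F_i)-\mu_0^\eta(F_i)\big|.$$
Convergence to $\nu$ would force $\Psi(p_\eta)\to0$. By (5.3) and Lemma 5.3, there is $\varepsilon_1\in(0,\varepsilon/2)$ such that, on $\mathcal W_n\cap\{|\Delta w_n|\le\varepsilon_1\}$,
$$c|\Delta w_n|-o(1)\le\Psi(p)\le C|\Delta w_n|+o(1).$$

Proposition 4.2(ii) provides a value $p^*$ with $|\Delta w_n|\lesssim|\lambda|$. This is less than $\varepsilon_1$ when $\lambda_0$ is small. Move $p$ away from $p^*$ in each direction until $|\Delta w_n|=\varepsilon_1$. By Proposition 4.2(i), the resulting interval lies in $\mathcal W_n$. By Proposition 4.2(ii), $\Psi\ge c|\lambda|-o(1)$ throughout it.

At each endpoint, one of the two integrals differs from its value at $p^*$ by at least $c\varepsilon_1-C|\lambda|-o(1)$. Both integrals increase with $p$, so the same is true beyond that endpoint. Outside the interval we thus have $\Psi\ge c\varepsilon_1-2C|\lambda|-o(1)$.

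For small $\lambda_0$, this shows that $\liminf_{\eta\to0}\inf_{p\in\mathbb R}\Psi(p)>0$. So no choice of $p_\eta$ gives convergence to $\nu$. ∎
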